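\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Vin}{Vin}
\DeclareMathOperator{\VinBun}{VinBun}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\cone}{cone}
\newcommand{\sHom}{R\mathcal{H}om}
\newcommand{\barBun}{\overline{\Bun}}
\newcommand{\tBun}{\widetilde{\Bun}}
\newcommand{\BC}{\mathcal{BC}}
\newcommand{\DV}{\mathbb{D}}
\newcommand{\DBZ}{\mathbb{D}_{\mathrm{BZ}}}
\newcommand{\DGS}{\mathbb{D}_{\mathrm{GS}}}
\newcommand{\Se}{\mathsf{S}}
\newcommand{\BA}{\mathbb{A}}
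\newcommand{\BP}{\mathbb{P}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\Fq}{\mathfrak{q}}
\newcommand{\Fs}{\mathfrak{s}}
\newcommand{\Fu}{\mathfrak{u}}

\begin{document}

\title[Deligne--Lusztig duality over the Fargues--Fontaine curve]{Deligne--Lusztig duality and the Drinfeld--Lafforgue--Vinberg compactification over the Fargues--Fontaine curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a quasi-split reductive group over a non-archimedean local field. Using the Vinberg semigroup, we compactify the diagonal of the stack $\Bun_G$ of $G$-bundles on the Fargues--Fontaine curve, and we compute the nearby cycles along the boundary.

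We deduce Deligne--Lusztig duality for the Fargues--Scholze category of sheaves on $\Bun_G$ with $\ell$-power torsion coefficients. The Bernstein--Zelevinsky dual of a compact admissible sheaf has a functorial filtration whose associated graded consists of the terms $\Eis_{P!}\CT_{P!}$ of the Aubert complex, applied to its Verdier dual. Over a field, the same holds for every compact sheaf, with Grothendieck--Serre duality in place of Verdier duality. This extends the duality theorem of Schneider--Stuhler and Bernstein--Bezrukavnikov from representations of one $p$-adic group to the whole automorphic side of the categorical local Langlands correspondence.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E$ be a non-archimedean local field, let $G$ be a quasi-split connected reductive group over $E$, and let $\Bun_G$ be the stack of $G$-bundles on the Fargues--Fontaine curve. Fargues and Scholze \cite{FS} glue the derived categories of smooth representations of the groups $G_b(E)$, for $b\in B(G)$, into a category $D(\Bun_G)$ of sheaves. This category has two dualities. Verdier duality $\DV$ extends the contragredient, and Bernstein--Zelevinsky duality $\DBZ$ extends the functor $\RHom_{G(E)}(-,C_c^\infty(G(E)))$. In this article we express each of them in terms of the other.

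Our tool is the Drinfeld--Lafforgue--Vinberg compactification. For an algebraic curve, Schieder \cite{Sch} computed its nearby cycles and showed that their Frobenius traces give the Bernstein asymptotics of the basic function. Over the Fargues--Fontaine curve the link with representation theory needs no traces. For split $G$, the fiber of the compactification over a pair of trivial bundles is the space of $E$-points of the wonderful compactification, which is the space on which Bezrukavnikov and Kazhdan \cite{BK} construct Bernstein's maps.

\subsection{The compactification}

We transplant Drinfeld's definition, as given in \cite{Sch}. Let $\Vin_G$ be the Vinberg semigroup and $T$ the Cartan torus of $G$. The stack $\VinBun_G$ classifies two $G$-bundles together with a generically non-degenerate section of the associated twist of $\Vin_G$. We set
$$\barBun_G=\VinBun_G/\underline{T(E)}.$$
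The diagonal $\Delta$ of $\Bun_G$ factors through the forgetful map
$$\bar\Delta:\barBun_G\longrightarrow\Bun_G\times\Bun_G .$$

For $G=\mathrm{SL}_2$ a point of $\VinBun_G$ is a non-zero map $\varphi:\CE_1\to\CE_2$ of rank two bundles with trivialized determinants. Since $\det\varphi$ lies in $E$, the base of this degeneration is totally disconnected, and the usual nearby cycles functor is not available. We work instead with the $*$-extension of the constant sheaf from the interior. On the boundary it carries an action of a lattice, which plays the role of monodromy.

\subsection{Stratifications}

The boundary has one piece for each standard parabolic $P=MU\ne G$. Let $j:\Bun_P\hookrightarrow\tBun_P$ be Drinfeld's compactification. The fiber of $\VinBun_G$ attached to $P$ is stratified by open and closed substacks of
$$\CR_P=\Bun_{P^-}\times_{\Bun_M}\tBun_P .$$
This stratification is coarser than the defect stratification of \cite{Sch}. Using it is what removes all correction terms from Theorem B.

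\subsection{Main results -- Geometry}

\begin{theoremA}
The map $\bar\Delta$ is proper. On $\CR_P$, the nearby cycles of the constant sheaf $\Lambda$ are the pullback of the complex $j_*\Lambda$ on $\tBun_P$.
\end{theoremA}

The precise statements are Theorems \ref{proper} and \ref{nearby}. For an algebraic curve the stalks of $j_*\Lambda$ are given by the cohomology of open Zastava spaces, so the second assertion is the counterpart of \cite[Theorem A]{Sch}. The first assertion also gives equivariant compactifications of moduli spaces of local shtukas at infinite level; see Subsection \ref{shtukas}.

\subsection{Main results -- Duality}

Let $\Eis_{P!}$ and $\CT_{P!}$ be the Eisenstein series and constant term functors of Hamann, Hansen and Scholze \cite{HHS}. Let $a_M$ be the dimension of the maximal split central torus of $M$. Recall that a sheaf on $\Bun_G$ is universally locally acyclic (ULA) exactly when its stalks are admissible complexes of representations.

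\begin{theoremB}
Let $A\in D(\Bun_G)$ be compact and ULA. Then $\DBZ A$ is ULA. It has a functorial filtration, finite over every quasi-compact open substack, with associated graded
$$\bigoplus_{P}\ \Eis_{P!}\CT_{P!}(\DV A)\,[-a_M].$$
The sum runs over all standard parabolics, including $G$.
\end{theoremB}

This is Theorem \ref{duality}. Its dual form, Theorem \ref{serre}, computes the Serre functor of $D(\Bun_G)$ on ULA sheaves. Theorem \ref{GS} removes the ULA hypothesis when the coefficients form a field. Proposition \ref{bernstein} identifies the first connecting map of the filtration with Bernstein's map.

Theorem B is modeled on the following fact. For a complex representation $\pi$ of $G(E)$ of finite length, $\RHom(\pi,C_c^\infty(G(E)))$ is isomorphic to the complex
$$\pi^\vee\longrightarrow\bigoplus_{P\ \mathrm{maximal}}i_Pr_P(\pi^\vee)\longrightarrow\cdots\longrightarrow i_Br_B(\pi^\vee)$$
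of Aubert \cite{Aub}, with the $P$-term in degree $a_M$. This is due to Schneider and Stuhler \cite{SS} and to Bernstein and Bezrukavnikov \cite{Bez}. Bernstein, Bezrukavnikov and Kazhdan \cite{BBK} proved it by means of the wonderful compactification, and we follow their plan of comparing functions with and without compact support. Theorem B does not follow by applying their result to each Harder--Narasimhan stratum. For a sheaf supported on one stratum, $\DV A$ can be non-zero on more special strata and $\DBZ A$ on more generic ones. The theorem therefore concerns the way in which the strata are glued.

For D-modules on the stack of bundles on an algebraic curve, Deligne--Lusztig duality was conjectured by Drinfeld and Wang \cite{DW} and by Gaitsgory (see also \cite{Ga}). It was proved by Chen \cite{Ch}, who also uses $\barBun_G$. Chen's statement involves enhanced Eisenstein series, which account for all the extensions between the graded pieces. We do not construct such functors here. On the Fargues--Fontaine curve, \cite{HHS} determines how each of the two dualities commutes with Eisenstein series; the case of $\DBZ$ was obtained independently by Takaya \cite{Ta}. To our knowledge no formula relating the two dualities on all of $\Bun_G$ was known. The finiteness theorems of \cite{HHS} are an essential input to ours.

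\subsection{Proofs via local models}

As in \cite{Sch}, we pass to a local model and contract it. Our model has a parabolic reduction on only one of the two bundles, and it contracts onto $\tBun_P$. Two difficulties arise.

First, the model is not smooth over $\VinBun_G$. We show that base change holds nevertheless, by modifying bundles at an auxiliary point. This device is adapted from \cite[Sec. 5]{BG}.

Second, the contraction is generated by a single automorphism $\delta$, and for such actions the contraction principle is false. We prove that it holds up to a complex that behaves like the module $\Lambda(\!(\delta)\!)$. Such complexes pair to zero with admissible representations, and this suffices.

\subsection{Structure of the article}

Section \ref{sec:comp} constructs the compactification and Section \ref{sec:strat} stratifies it. Sections \ref{sec:geom} and \ref{sec:dual} contain the statements of the theorems. Section \ref{sec:model} treats the geometry of the local model, Section \ref{sec:sheaves} computes the nearby cycles, and Section \ref{sec:proofdual} proves the duality theorems.

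\subsection{Conventions and notation}

Fix a uniformizer $\varpi$ of $E$ and an algebraic closure $k$ of its residue field $\mathbb F_q$. We work with small v-stacks over $k$. We write $X_S$ for the Fargues--Fontaine curve over a perfectoid space $S$. A condition holds \emph{generically} on $X_S$ if on each geometric fiber it holds outside a divisor. A section of a vector bundle that vanishes generically is zero.

The coefficient ring $\Lambda$ is any commutative ring killed by a power of a prime $\ell\nmid q$, with a chosen square root of $q$. We write $D(Y)=D_{\text{\'et}}(Y,\Lambda)$ and use the six operations of \cite{ECD} and \cite{GHW}; all functors are derived. We do not treat coefficients of characteristic zero. \emph{Smooth} means cohomologically smooth. \emph{Proper} maps are also required to be representable in spatial diamonds, locally of finite transcendence dimension. Smooth base change holds for $*$-pushforward along arbitrary maps \cite[Prop. 23.16]{ECD}.

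For a vector bundle $\CA$ on $X_S$ let $\BC(\CA)$ be its Banach--Colmez space of sections, and put $\BP(\CA)=(\BC(\CA)\smallsetminus0)/\underline{E^\times}$. We use two facts.
\begin{itemize}
\item[(B1)] $\BC(\CA)$ is partially proper over $S$, and $\BP(\CA)$ is proper over $S$ \cite[Prop. II.2.16]{FS}.
\item[(B2)] Pullback is fully faithful along any torsor under an affine space, or under $\BC(\CA)$ with $\CA$ of positive slopes \cite[Prop. V.2.1]{FS}, \cite[Lemma 2.2]{HI}.
\end{itemize}

\section{The compactification and the degeneration}\label{sec:comp}

\subsection{The Vinberg semigroup}

Fix $T\subset B\subset G$ over $E$. Standard parabolics $P=MU$ are taken to be defined over $E$, and $P^-=MU^-$ is the opposite parabolic. Let $I$ be the set of simple roots over a separable closure, and let $I_M\subset I$ be those of $M$. The simple roots embed the adjoint torus in an $E$-form $T^+_{\mathrm{ad}}$ of $\BA^I$. We write $\bar t$ for the image of $t\in T$. Let $\BA_P\subset T^+_{\mathrm{ad}}$ be the locus where $c_i=1$ for all $i\in I_M$. Let $c_P\in\BA_P$ be the point whose remaining coordinates vanish.

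The Vinberg semigroup $\Vin_G$ is an affine monoid over $E$ with unit group $(G\times T)/Z_G$. The group $G\times G$ acts by $(g_1,g_2)y=g_2yg_1^{-1}$. An element $t\in T$ defines a central element $[t]$. There is a $G\times G$-invariant homomorphism $v:\Vin_G\to T^+_{\mathrm{ad}}$ with $v^{-1}(1)=G$. It has a multiplicative section $\Fs$ satisfying
$$[t]=t\,\Fs(\bar t).$$
The elements of $\Fs(\BA_P)$ commute with $M$. Put $e_P=\Fs(c_P)$. The non-degenerate locus $\Vin_G^\circ$ is the open union of the orbits of the points $\Fs(c)$.

The following facts may be checked over a separable closure. See \cite{V}, \cite[Ch. 6]{BKu}, \cite[App. D]{DG}, \cite{Wa} and the recollections in \cite[Secs. 2, 3, 6]{Sch}.
\begin{itemize}
\item[(V1)] $\Vin_G^\circ$ is a $T$-torsor over the wonderful compactification of the adjoint group. The functions on $\Vin_G$ of $T$-weight $\mu$ are the sections of the corresponding line bundle. This bundle is globally generated for dominant $\mu$ and very ample for regular dominant $\mu$. The functions of dominant weight generate $\CO(\Vin_G)$ over $\CO(T^+_{\mathrm{ad}})$.
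\item[(V2)] The stabilizer of $e_P$ is $P^-\times_MP$, and $v^{-1}(c_P)$ is the affine closure of its orbit. The closure of $Ge_P\cong G/U$ in $\Vin_G$ is the affine closure $\overline{G/U}$.
\item[(V3)] The map $(u^-,m,c,u)\mapsto u^-m\,\Fs(c)\,u$ is a dense open immersion of $U^-\times M\times\BA_P\times U$ into $v^{-1}(\BA_P)$. Its image consists of the $y$ with $e_Pye_P\in Me_P$.
\end{itemize}
By (V2) and (V3), the formula $r(y)=ye_P$ defines a retraction of $v^{-1}(\BA_P)$ onto $\overline{G/U}$, and
\begin{equation}\label{retraction}
r^{-1}(G/U)=G\,\Fs(\BA_P)\,U,\qquad r^{-1}(e_P)=\Fs(\BA_P)\,U\cong\BA_P\times U.
\end{equation}

\subsection{Compactification of the diagonal}

An $S$-point of $\VinBun_G$ is a triple $(\CE_1,\CE_2,\varphi)$. Here $\CE_1$ and $\CE_2$ are $G$-bundles on $X_S$, and $\varphi$ is a section of the associated twist of $\Vin_G$ that lies generically in $\Vin_G^\circ$. Since $\BC(\CO)=\underline E$, the map $v$ induces a map from $\VinBun_G$ to the locally profinite set $T^+_{\mathrm{ad}}(E)$. Its fiber over $1$ is $\Bun_G$. The group $T(E)$ acts by $\varphi\mapsto[t]\varphi$, and $\barBun_G$ is the quotient.

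\begin{theorem}\label{proper}
The map $\bar\Delta:\barBun_G\to\Bun_G\times\Bun_G$ is proper.
\end{theorem}

The corresponding statement for an algebraic curve is proved in \cite{FKM}.

\begin{proof}
Choose a finite Galois-stable set $\Xi$ of dominant weights. We require that it generates the weight lattice, that it contains a regular weight, and that the functions with weights in $\Xi$ generate $\CO(\Vin_G)$ over $\CO(T^+_{\mathrm{ad}})$. Let $\mathsf A_\mu$ be the dual of the space of functions of weight $\mu$. Then
$$\mathsf A=\prod_{\mu\in\Xi}\mathsf A_\mu,\qquad \mathsf A^\circ=\prod_{\mu\in\Xi}(\mathsf A_\mu\smallsetminus0),\qquad \mathsf T=\mathbb G_m^\Xi\supset T$$
descend to $E$. By (V1), $\Vin_G$ is closed in $T^+_{\mathrm{ad}}\times\mathsf A$, and $\Vin_G^\circ$ is the preimage of $\mathsf A^\circ$. Moreover $\mathsf Z=\Vin_G^\circ\times^T\mathsf T$ is closed in $\mathsf A^\circ$, being the preimage of the wonderful compactification in $\prod\BP(\mathsf A_\mu)$.

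Fix $\CE_1,\CE_2$ over $S$. Let $\mathcal W$ be the space of sections of the twist of $\mathsf A$ that lie generically in $\mathsf A^\circ$. The quotient $\mathcal W/\underline{\mathsf T(E)}$ is a product of projectivized Banach--Colmez spaces. There is one factor for each Galois orbit in $\Xi$, formed over the corresponding extension of $E$. By (B1) this product is proper. So it suffices to show that
$$\VinBun_G|_S\times^{T(E)}\underline{\mathsf T(E)}\longrightarrow\mathcal W$$
is a closed immersion.

Let $w$ be a point of $\mathcal W$. After a v-cover there is a divisor $x$ of degree one along which $w$ lies in $\mathsf A^\circ$. We impose three closed conditions in turn.

The first is that $w(x)$ lies in the twist of $\mathsf Z$. Applying $v$ then gives a map $x\to T^+_{\mathrm{ad}}\times^T\mathsf T$. The second is that this map factors through the closed set of $E$-points
$$T^+_{\mathrm{ad}}(E)\times^{T(E)}\mathsf T(E).$$
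Locally it then lifts to a pair $(c,t)$, unique up to $T(E)$. The third condition is that the section $(c,t^{-1}w)$ satisfies the equations of $\Vin_G$ on the whole curve. This is the vanishing of a section of a vector bundle, and is closed by (B1).

If the three conditions hold, then $(c,t^{-1}w)$ is non-degenerate at $x$, and together with $t$ it gives a preimage of $w$. Evaluating at $x$ shows that every preimage arises in this way.
\end{proof}

\subsection{A lattice version}\label{lattice}

For computations we replace $T(E)$ by a lattice. Let $\Gamma_M$ be the group of central cocharacters of $M$ defined over $E$. It has rank $a_M$. We embed it in the center of $M(E)$ by evaluating at $\varpi$. Let $\BT$ be the closure of the image of $\Gamma_T$ in $T^+_{\mathrm{ad}}(E)$, and set
$$\CV=\VinBun_G|_{\BT},\qquad \overline\CV=\CV/\Gamma_T .$$
The group $T(E)/\Gamma_T$ is compact. So Theorem \ref{proper} shows that $\overline\CV$ is proper over $\Bun_G\times\Bun_G$. The diagonal factors through a map
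$$\beta:\Bun_G\longrightarrow\overline\CV,$$
which is a $\Gamma_G$-torsor over an open substack.

The coordinates of points of $\BT$ lie in $\varpi^\BZ\cup\{0\}$. Hence $\BT_P=\BT\cap\BA_P(E)$ is open in $\BT$. Its preimage in $\Gamma_T$ is $\Gamma_M$. Also, the points of $\BT$ whose non-zero coordinates are exactly those in $I_M$ form the discrete orbit $\Gamma_T\cdot c_P\cong\Gamma_T/\Gamma_M$. Put
$$\CV_{\geqslant P}=\CV|_{\BT_P},\qquad\CV_P=\CV|_{c_P}.$$
Then $\overline\CV$ is stratified by the stacks $\CV_P/\Gamma_M$. The stratum of $P$ is closed in the open substack $\CV_{\geqslant P}/\Gamma_M$, which is the union of the strata of the parabolics containing $P$.

\subsection{Local shtukas}\label{shtukas}

Let $\mathrm{Sht}$ be the moduli space of modifications from $\CE_b$ to $\CE_{b'}$ bounded by a cocharacter $\mu$, at a fixed untilt. Its period map to the Schubert variety $\Gr_{\leqslant\mu}$ is a base change of $\Delta$. By Theorem \ref{proper} the same base change of $\bar\Delta$ is a proper spatial diamond. The automorphism groups of $\CE_b$ and $\CE_{b'}$ act on it. It contains $\mathrm{Sht}/\underline{Z_G(E)}$ as a locally closed subspace, which is open if $E$ has characteristic zero.

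\section{The degree stratification}\label{sec:strat}

\subsection{Recollections}\label{eis}

Let $\Fp:\Bun_P\to\Bun_G$ and $\Fq:\Bun_P\to\Bun_M$ be the natural maps, and define $\Fp^-,\Fq^-$ likewise for $P^-$. The map $\Fq$ is smooth. Its dualizing complex is $\Fq^*L^{\otimes2}$, where $L$ is an invertible complex made from the modulus character and a shift \cite{HI}. The corresponding complex for $P^-$ is $L^{-1}$. Following \cite{HHS}, set
$$\Eis_{P!}=\Fp_!\Fq^*(-\otimes L),\qquad\Eis_{P*}=\Fp_*\Fq^*(-\otimes L),\qquad\CT_{P!}=L\otimes\Fq_!\Fp^*,$$
and let $\CT_{P*}$ be the right adjoint of $\Eis_{P!}$. By \cite[Thm. 1.2.1]{HHS}:
\begin{itemize}
\item[(E1)] $\CT_{P*}\cong\CT_{P^-!}$, and this functor preserves ULA objects. The same holds with $P$ and $P^-$ exchanged.
\item[(E2)] $\Eis_{P!}$ and $\Eis_{P*}$ send ULA objects supported on finitely many components to ULA objects.
\item[(E3)] $\DV\Eis_{P!}\cong\Eis_{P*}\DV$ and $\DV\CT_{P!}\cong\CT_{P*}\DV$.
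\end{itemize}
The \emph{degree} of an $M$-bundle $\CM$ is the degree of $\chi(\CM)$, where $\chi$ is the determinant of the action of $M$ on the Lie algebra $\Fu$ of $U$. A superscript $m$ denotes restriction to $M$-bundles of degree $m$.

Drinfeld's stack $\tBun_P$ classifies triples $(\CM,\CE,\kappa)$. Here $\CM$ is an $M$-bundle, $\CE$ is a $G$-bundle, and $\kappa$ is a section of the twist of $\overline{G/U}$ that lies generically in $G/U$. The maps $\Fp$ and $\Fq$ extend along the open immersion $j:\Bun_P\to\tBun_P$ to maps $\tilde\Fp$ and $\tilde\Fq$.

Locally on $S$, an $S$-point of $\tBun_P$ lies in $G/U$ outside a relative divisor. Indeed, the locus where it does not is cut out by a section of a vector bundle $\CA$ that is non-zero on each fiber. Locally there is a map $\CA\to\CO(n)$ under which this section stays non-zero on each fiber.

\begin{lemma}\label{star}
Let $V\in D(\Lambda)$, and let $F\in D(\Bun_M)$ be supported on one component. Then
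$$\tilde\Fp_!(\tilde\Fq^*F\otimes j_*V)\cong\Fp_*\Fq^*F\otimes V,$$
naturally in $F$ and $V$.
\end{lemma}

\begin{proof}
We must show that the natural maps $j_*\Lambda\otimes V\to j_*V$ and $\tilde\Fp_!(\tilde\Fq^*F\otimes j_*\Lambda)\to\Fp_*\Fq^*F$ are isomorphisms. The second map exists because $\tilde\Fp$ is separated. To see this, note that two points over one $G$-bundle agree if and only if their generic $P$-reductions agree and the resulting isomorphism of $M$-bundles has no poles. Both conditions are closed.

Assume first that the derived group of $G$ is simply connected. By \cite[Thm. 1.2.2]{HHS}, $\tilde\Fp$ is proper over each component of $\Bun_M$, and $j_!\Fq^*L$ is ULA over $\Bun_M$. Hence $j_!\Fq^!\Lambda$ is ULA as well, with relative Verdier dual $j_*\Lambda$. By \cite[Prop. IV.2.19]{FS}, for every $F'\in D(\Bun_M)$ we get
$$j_*\Lambda\otimes\tilde\Fq^*F'\cong\sHom(j_!\Fq^!\Lambda,\tilde\Fq^!F')\cong j_*\Fq^*F'.$$
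Both assertions follow.

In general choose a $z$-extension $G'\to G$. The map $\Bun_{G'}\to\Bun_G$ is smooth and surjective, and it pulls $\Bun_P$ back to $\Bun_{P'}$. Consider
$$e:\tBun_{P'}\longrightarrow\tBun_P\times_{\Bun_G}\Bun_{G'}.$$
Over a pair of components of $\Bun_M$ and $\Bun_{G'}$ lie only finitely many components of $\Bun_{M'}$. There the source of $e$ is proper over $\Bun_{G'}$ and the target is separated, so $e$ is proper. By smooth base change $j_*V$ pulls back to $e_*j'_*V$. The projection formula for $e$ now reduces both assertions to those for $G'$.
\end{proof}

\subsection{The stratification}

The stack $\CR_P=\Bun_{P^-}\times_{\Bun_M}\tBun_P$ classifies a $P^-$-bundle, a $G$-bundle and a section $\kappa$ as above. By (V2) the inclusion $\overline{G/U}\subset v^{-1}(c_P)$ is $P^-\times G$-equivariant. It therefore induces a map $\CR_P\to\CV_P$.

\begin{proposition}\label{strata}
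\begin{itemize}
\item[(a)] For $m\in\BZ$ the maps $\CR_P^m\to\CV_P$ are locally closed immersions, and their images partition $\CV_P$. For every $m$ the union of the strata of degree $\geqslant m$ is open.
\item[(b)] If $\CE_2$ lies in a given quasi-compact open substack of $\Bun_G$, then $m$ is bounded above. If $\CE_1$ does too, then only finitely many components of $\Bun_M$ occur.
\end{itemize}
\end{proposition}

\begin{proof}
Let $G/P^-\subset\BP(V_1)$ and $G/P\subset\BP(V_2)$ be the anticanonical embeddings, with base points spanned by $v_1$ and $v_2$. These vectors have $M$-weights $\chi^{-1}$ and $\chi$. By (V2) there is an equivariant map $v^{-1}(c_P)\to V_1\otimes V_2$ sending $e_P$ to $v_1\otimes v_2$. Let $\CA_i$ be the twist of $V_i$ by $\CE_i$. A point of $\CV_P$ thus gives a section $s$ of $\CA_1\otimes\CA_2$, generically of rank one.

At a geometric point, $s$ determines line subbundles $\CL_1^{-1}\subset\CA_1$ and $\CL_2\subset\CA_2$, and a non-zero map $\CL_1\to\CL_2$. Let $m_1\leqslant m_2$ be the degrees of $\CL_1$ and $\CL_2$. Locally on $\Bun_G\times\Bun_G$, the function $m_1$ is bounded below and $m_2$ is bounded above.

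Let $Q_m\to\CV_P$ classify a line bundle $\CL$ of degree $m$ and a factorization $s=a\otimes b$, where $a$ is a section of $\CA_1\otimes\CL$ and $b$ is a section of $\CA_2\otimes\CL^{-1}$. This map is a base change of
$$\BP(\CA_1(m))\times\BP(\CA_2(-m))\longrightarrow\BP(\CA_1\otimes\CA_2),$$
so it is proper by (B1). Its geometric fibers classify the line bundles of degree $m$ between $\CL_1$ and $\CL_2$. Thus $\{m_1\leqslant m\leqslant m_2\}$ is a closed substack. Taking locally finite unions, we find that $\{m_1\leqslant m\}$ is closed for every $m$.

Over the open substack $\{m_1\geqslant m\}$ the proper map $Q_m\to\CV_P$ is injective on geometric points. It is therefore a closed immersion, with image $\{m_1=m\}$. On this image the section $a$ vanishes nowhere. It lies generically, hence everywhere, in the cone over $G/P^-$. So it defines a reduction of $\CE_1$ to $P^-$, of degree $m$. Relative to this reduction, $\varphi$ lies generically in $Ge_P$, hence everywhere in $\overline{G/U}$. We have constructed an inverse of the map $\CR_P^m\to\{m_1=m\}$. This proves (a) and the first part of (b).

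Finally, let $\mu$ be a $G$-dominant character of $M$ defined over $E$. At a point of $\CR_P$, the line bundle $\mu(\CM)^{-1}$ embeds in a vector bundle associated with $\CE_1$. Likewise $\mu(\CM)$ embeds in one associated with $\CE_2$. So the degree of $\mu(\CM)$ is bounded on both sides. These characters span the group of $E$-rational characters of $M$. Their degrees therefore determine the component of $\CM$ up to finitely many choices.
\end{proof}

\section{Statements of theorems -- Geometry}\label{sec:geom}

\subsection{The monodromy action}\label{monodromy}

Fix $P$ and write $\Gamma=\Gamma_M$. The group $\Gamma$ acts on $\tBun_P$ and on $\CR_P$ by $\kappa\mapsto[\gamma]\kappa$, leaving the bundles unchanged. The map $\CR_P\to\CV_P$ is equivariant. Since $[\gamma]e_P=e_P\gamma$, the central automorphism $\gamma$ of $\CM$ identifies a point of $\tBun_P$ with its translate. Therefore
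\begin{equation}\label{gerbe}
\tBun_P/\Gamma\cong\tBun_P\times B\Gamma,\qquad\CR_P/\Gamma\cong\Bun_{P^-}\times_{\Bun_M}(\tBun_P/\Gamma).
\end{equation}
The first isomorphism is over $\Bun_G$. It identifies complexes on $\tBun_P/\Gamma$ with complexes on $\tBun_P$ carrying an action of $\Gamma$. The pullback of $F\in D(\Bun_M)$ becomes $\tilde\Fq^*F$, with $\Gamma$ acting through the center of $M(E)$. The $!$-pushforward along $B\Gamma$ is group homology $(-)_{h\Gamma}$. We fix an orientation of $\Gamma$, so that $(-)_{h\Gamma}\cong R\Gamma(\Gamma,-)[a_M]$.

For a complex $J$, write $\Coind J=\prod_{\gamma\in\Gamma}J$ with the translation action. Call a complex $N$ with $\Gamma$-action \emph{negligible} if there is $\delta\in\Gamma$ such that $f(\delta)$ is an automorphism of $N$ for every $f\in1+t\Lambda[t]$. For $\Gamma=\delta^\BZ$ the basic example is $\Lambda(\!(\delta)\!)$.

\subsection{Main theorem about nearby cycles}

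Let $V\in D(\Lambda)$; the main case is $V=\Lambda$. Let $\CF$ be the pullback to $\CV$ of the complex $\beta_*V$. Let $\mathsf q:\CR_P\to\tBun_P$ be the projection.

\begin{theorem}\label{nearby}
There is a complex $\Phi_P$ with $\Gamma$-action on $\tBun_P$, functorial in $V$, with the following properties.
\begin{itemize}
\item[(a)] The $*$-restriction of $\CF$ to $\CR_P$ is equivariantly isomorphic to $\mathsf q^*\Phi_P$.
\item[(b)] There is a natural equivariant map $\Coind(j_*V)\to\Phi_P$ whose cone is negligible.
\end{itemize}
\end{theorem}

\begin{corollary}\label{pairing}
For every ULA complex $F\in D(\Bun_M)$ there is an isomorphism
$$R\Gamma(\Gamma,\tilde\Fq^*F\otimes\Phi_P)\cong\tilde\Fq^*F\otimes j_*V,$$
natural in $F$ and $V$.
\end{corollary}

For $F=V=\Lambda$ this reads $R\Gamma(\Gamma,\Phi_P)\cong j_*\Lambda$. The pullback of this complex to $\CR_P$ is what Theorem A calls the nearby cycles.

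\section{Statements of theorems -- Duality}\label{sec:dual}

\subsection{Recollections}

The dualizing complex of $\Bun_G$ is isomorphic to $\Lambda$ \cite[Prop. 1.1]{HI}, and we fix such an isomorphism. Then $\DV=\sHom(-,\Lambda)$, and $R\Gamma_c(\Bun_G,-)$ is left adjoint to pullback from the point. We recall the following from \cite[Secs. V.4--V.7]{FS}.
\begin{itemize}
\item[(D1)] $D(\Bun_G)$ is compactly generated. A compact object is supported on a quasi-compact open substack and has compact stalks.
\item[(D2)] $A$ is ULA if and only if $\RHom(C,A)$ is perfect for all compact $C$. Equivalently, $(i_b^*A)^K$ is perfect for all $b$ and all open pro-$p$ subgroups $K\subset G_b(E)$. Verdier duality is an involution on ULA objects.
\item[(D3)] $\DBZ$ is an involution on compact objects, characterized by
$$\RHom(\DBZ C,A)=R\Gamma_c(\Bun_G,C\otimes A).$$
By the K\"unneth formula it commutes with exterior products.
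\end{itemize}

\subsection{The Serre functor}

Let $p_1,p_2$ be the projections of $\Bun_G\times\Bun_G$. Define
$$\Se_V(A)=p_{2!}(p_1^*A\otimes\Delta_*V),\qquad\Se=\Se_\Lambda .$$
We check in Lemma \ref{kernel} that $\Se(A)=\DV\DBZ A$ for compact $A$. Hence, for compact $A$ and arbitrary $A'$,
$$\RHom(A',\Se A)=\RHom_\Lambda(\RHom(A,A'),\Lambda).$$
Thus $\Se$ is the Serre functor of $D(\Bun_G)$.

\begin{theorem}\label{serre}
Let $A\in D(\Bun_G)$ be ULA.
\begin{itemize}
\item[(a)] $\Se_V(A)$ has a finite increasing filtration whose $s$-th graded piece is a direct sum of complexes $\Se_{V,P}(A)$, one for each $P$ with $a_M=s$.
\item[(b)] Each $\Se_{V,P}(A)$ has an exhaustive decreasing filtration with graded pieces
$$\Eis_{P*}\CT^m_{P*}(A)\otimes V\,[a_M],\qquad m\in\BZ .$$
Over any quasi-compact open substack its terms vanish for $m\gg0$. If $A$ is compact, only finitely many components of $\Bun_M$ contribute there.
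\end{itemize}
Both filtrations are functorial in $A$ and $V$.
\end{theorem}

\subsection{Deligne--Lusztig duality}

\begin{theorem}\label{duality}
Let $A\in D(\Bun_G)$ be compact and ULA. Then $\DBZ A$ is ULA. It has a functorial filtration indexed by pairs $(s,m)$, finite over every quasi-compact open substack, with graded pieces
$$\bigoplus_{P:\ a_M=s}\Eis_{P!}\CT_{P!}^m(\DV A)\,[-s].$$
\end{theorem}

Since $\Lambda$ is arbitrary, we may vary it to treat all compact objects. Let $\Lambda$ be a field and $R=\Lambda[t_1,\dots,t_n]$. Suppose that $A\in D(\Bun_G,\Lambda)$ is given a lift to a ULA object of $D(\Bun_G,R)$. Its \emph{Grothendieck--Serre dual} is
$$\DGS A=\sHom_R(A,R)[n],$$
regarded as a complex of $\Lambda$-modules.

\begin{theorem}\label{GS}
Let $\Lambda$ be a field and let $A\in D(\Bun_G,\Lambda)$ be compact. Then $A$ admits such a lift. For any such lift, $\DBZ A$ has a filtration, finite over every quasi-compact open substack, with associated graded
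$$\bigoplus_P\ \Eis_{P!}\CT_{P!}(\DGS A)\,[-a_M].$$
\end{theorem}

\subsection{The Bernstein map}

Let $P$ be a maximal proper parabolic and let $A$ be ULA. The filtration of Theorem \ref{serre} has a connecting map $\Se_{\Lambda,P}(A)\to A[a_M]$. The open substack $\Bun_{P^-}\times_{\Bun_M}\Bun_P$ of $\CV_P$ contributes a map from $\Eis_{P!}\CT_{P^-!}(A)[a_M]$ to $\Se_{\Lambda,P}(A)$; see Subsection \ref{proofserre}. Composing them, we obtain
$$\epsilon:\Eis_{P!}\CT_{P^-!}(A)\longrightarrow A .$$
On the other hand, the open substack $\Bun_M\subset\Bun_P\times_{\Bun_G}\Bun_{P^-}$ of transversal reductions gives a map $\eta:\mathrm{id}\to\CT_{P^-!}\Eis_{P!}$.

\begin{proposition}\label{bernstein}
The composite $\CT_{P^-!}(\epsilon)\circ\eta$ is the identity of $\CT_{P^-!}(A)$, up to a sign that depends only on the chosen orientations.
\end{proposition}

This is the triangle identity that determines the counit of an adjunction with unit $\eta$. It is the identity that characterizes Bernstein's map in the second adjointness theorem; compare \cite{BK} and \cite{DG}.

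\section{Proofs I --- The local model}\label{sec:model}

In this section and the next we fix $P$ and write $\Gamma=\Gamma_M$. Choose $\lambda\in\Gamma$ pairing positively with the simple roots outside $I_M$. Let $\Fu=\bigoplus_{i>0}\Fu_i$ be the resulting grading. Let $\Bun_M^+\subset\Bun_M$ be the open substack where the vector bundle $\Fu^-_\CM$ has only positive slopes.

\subsection{Definition of the local model}

Let $Y$ classify a point $c\in\BT_P$, a $P$-bundle $\CP$, a $G$-bundle $\CE$, and a section $\varphi$ of the twist of $v^{-1}(c)$ that lies generically in $r^{-1}(G/U)$. It is an open substack of $\Bun_P\times_{\Bun_G}\CV_{\geqslant P}$. Let
$$\rho:Y\longrightarrow\CV_{\geqslant P}$$
be the projection. By the Jacobian criterion \cite[Thm. IV.4.2]{FS}, $\Fp$ is smooth wherever $(\mathfrak g/\operatorname{Lie}P)_\CP$ has positive slopes. This bundle has a filtration with associated graded $\Fu^-_\CM$. So $\rho$ is smooth over $\Bun_M^+$.

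The retraction $r$ and the inclusion of $\overline{G/U}$ give maps
\begin{align*}
\pi&:Y\to\tBun_P,&(c,\CP,\CE,\varphi)&\mapsto(\CP/U,\CE,\varphi e_P),\\
\sigma&:\tBun_P\to Y,&(\CM,\CE,\kappa)&\mapsto(c_P,\CM\times^MP,\CE,\kappa),
\end{align*}
with $\pi\sigma=\mathrm{id}$. The maps $\rho$, $\pi$ and $\sigma$ are $\Gamma$-equivariant. The fiber of $Y$ over $c=1$ is $\Bun_P$, and on it $\pi$ restricts to $j$.

By \eqref{gerbe} we obtain an action of $\Gamma$ on $Y$ \emph{over} $\tBun_P$, fixing $\sigma$. In local trivializations it is $\varphi\mapsto[\gamma]\varphi\gamma^{-1}$. Let $\delta$ be the automorphism given by $\gamma=\lambda(\varpi)$.

\subsection{Contracting the local model}

Let $W\to S$ be partially proper and representable in locally spatial diamonds, locally of finite transcendence dimension. Let $\sigma$ be a section and $\delta$ an automorphism over $S$ fixing $\sigma$. We call $W$ a \emph{cone} if it has a closed subspace $K$, proper over $S$, such that:
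\begin{itemize}
\item $\delta K\subset K$;
\item $\bigcap_n\delta^nK=\sigma(S)$;
\item the interiors of the subspaces $\delta^{-n}K$ cover $W$.
\end{itemize}
Cones are stable under base change and under products. They are also stable under passage to closed $\delta$-invariant subspaces containing $\sigma(S)$.

\begin{lemma}\label{image}
Let $W'\to W$ be an open surjective map of spaces as above, compatible with $\sigma$ and $\delta$. If $W'$ is a cone, so is $W$.
\end{lemma}

\begin{proof}
Let $K$ be the image of $K'$. It is closed and proper over $S$, and only the second condition needs proof. Take a geometric point of $W$ lying in every $\delta^nK$. Its fibers in the spaces $\delta^nK'$ form a decreasing sequence of non-empty closed subsets of a quasi-compact space. They have a common point, which lies on the section.
\end{proof}

\begin{proposition}\label{cone}
The space $Y\to\tBun_P$ is a cone v-locally on $\tBun_P$.
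\end{proposition}

\begin{proof}
Let $(\CM,\CE,\kappa)$ be an $S$-point of $\tBun_P$. Localizing on $S$, choose an affinoid relative divisor $D$ outside which $\kappa$ lies in $G/U$. Let $B^+$ be the completed ring of functions along $D$, let $\xi$ generate the ideal of $D$, and put $B=B^+[1/\xi]$. We may assume that $\CM$ and $\CE$ are trivialized over $B^+$. Since $U$-torsors on affine schemes are trivial, $\kappa=ge_P$ for some $g\in G(B)$.

\emph{Step 1: Coordinates.} Fix $c$. By \eqref{retraction}, the fiber of $r$ over $\kappa$ inside $v^{-1}(c)$ is a $U_\CM$-torsor outside $D$. For a point of $Y_S$, the section $\varphi$ identifies this torsor with the $U_\CM$-torsor defined by $\CP$. So by Beauville--Laszlo gluing, a point of $Y_S$ over $c$ is an extension of this torsor across $D$ for which $\varphi$ has no poles. Over $B$ the torsor has the section $g\,\Fs(c)$. Writing $\Gr_U$ for the v-sheaf $U(B)/U(B^+)$, we find
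$$Y_S=\{(c,u)\in\BT_P\times\Gr_U\ :\ g\,\Fs(c)\,u\in\Vin_G(B^+)\}.$$
The condition is closed. The section $\sigma$ is $(c_P,1)$. From $[\gamma]=\gamma\,\Fs(\bar\gamma)$ we get
$$\delta(c,u)=(\bar\gamma c,\ \gamma u\gamma^{-1}),\qquad\gamma=\lambda(\varpi).$$

\emph{Step 2: Boundedness.} The subvariety $r^{-1}(e_P)\cong\BA_P\times U$ is closed in $\Vin_G$. So the coordinates of $u$ are values of regular functions on $\Vin_G$ at $g^{-1}\varphi$. As $g$ is fixed and $\varphi$ is integral, their poles are bounded. Hence for some $n>0$ the space $Y_S$ is closed in $\BT_P\times\Gr_U^n$, where
$$\Gr_U^n=\bigl(\lambda(\xi)^{-n}U(B^+)\lambda(\xi)^n\bigr)/U(B^+).$$
The factor $\BT_P$ is a cone, with $K=\{|c_i|\leqslant1\}$. It remains to treat $\Gr_U^n$.

\emph{Step 3: The Grassmannian.} Filter $U$ by the weights of $\lambda$. This exhibits $\Gr_U^n$ as an iterated torsor under the groups $\Fu_i\otimes\xi^{-ni}B^+/B^+$. So it is a partially proper locally spatial diamond over $S$. Choose a $\lambda$-equivariant isomorphism of varieties $U\cong\Fu$ with identity differential. It gives a map
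$$\prod_i\Fu_i\otimes\BC(\CO(niD))\longrightarrow\Gr_U^n .$$
This map is a torsor under $\underline{U(E)}$. That follows by induction on the filtration from the exact sequences of v-sheaves
$$0\to\underline E\to\BC(\CO(niD))\to\xi^{-ni}B^+/B^+\to0 .$$
In particular the map is open and surjective. It is equivariant if $\delta$ acts on the $i$-th factor by $\varpi^i$.

By Lemma \ref{image} it suffices to show that $\BC(\CO(d))$ is v-locally a cone for multiplication by $\varpi^i$. Evaluation at $d+1$ disjoint untilts maps it to an affine space. This map is a closed immersion, because $\BC(\CO(-1))=0$ and $\BC(\CO(-1)[1])$ is separated \cite[Prop. II.2.5]{FS}. An affine space is a cone, with $K$ the closure of the unit polydisc.
\end{proof}

\subsection{Twisting at an auxiliary point}\label{twist}

Each of the stacks $\CV_{\geqslant P}$, $Y$, $\CR_P$ and $\tBun_P$ classifies an $H$-bundle together with a section of the twist of an affine $H$-variety. The group $H$ is $G\times G$, $P\times G$, $P^-\times G$ or $M\times G$ respectively. The section lies generically in the open orbit of the base point $\Fs(c)$, where $c=c_P$ in the last two cases. By (V2) and (V3) the orbit map is smooth. So the stabilizer $\mathsf H$ of the base point is a smooth affine group scheme over $\BA_P$, or over $c_P$. In each case it contains the diagonal copy of $M$.

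Let $W$ be one of these four stacks. Put $\mathsf D=\operatorname{Spa}k(\!(t^{1/p^\infty})\!)$, which is smooth over the point. Its Lubin--Tate untilt is a divisor $x$ of degree one on $X_{\mathsf D}$. Every divisor of degree one is v-locally a pullback of $x$. From now on $B^+$, $\xi$ and $B$ refer to $x$.

Let $W^{(0)}\subset W\times\mathsf D$ be the open substack where the section lies in the open orbit at $x$. Let $W^{(\infty)}\to W^{(0)}$ be the $\mathsf H(B^+)$-torsor of trivializations over $B^+$ in which the section is the base point. Let $K_n$ be the kernel of $\mathsf H(B^+)\to\mathsf H(B^+/\xi^n)$, and set $W^{(n)}=W^{(\infty)}/K_n$. The forgetful maps $W^{(n+1)}\to W^{(n)}$ are torsors under $\mathsf H$ or under affine spaces. So they are smooth and surjective, as is $W^{(0)}\to W$.

The group $\mathsf H(B)$ acts on $W^{(\infty)}$ by regluing. For $\mu\in\Gamma$, let $\tau$ be the action of $\mu(\xi)$. The algebra $\CO(\mathsf H)$ is generated over the base by finitely many functions that vanish on the unit section and are homogeneous under conjugation by $\mu$. If $N$ bounds their weights, then
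$$\tau^{\pm1}K_{n+N}\tau^{\mp1}\subset K_n\qquad\text{for all }n\geqslant0 .$$
So $\tau$ and $\tau^{-1}$ induce surjective maps $W^{(n+N)}\to W^{(n)}$. In particular we have two maps
$$t_0,\ t_\mu:W^{(N)}\longrightarrow W,$$
the forgetful map and the map induced by $\tau$. Both preserve $c$. We take the same $N$ for all four stacks. Then $t_0$ and $t_\mu$ are compatible with $\rho$, with $\CR_P\to\CV_{\geqslant P}$ and with $\mathsf q$.

\begin{lemma}\label{cover}
Let $W$ be $Y$ or $\tBun_P$, and let $W^+$ be the preimage of $\Bun_M^+$. Then the open substacks $t_0(t_\mu^{-1}W^+)$, for $\mu\in\BZ\lambda$, cover $W$.
\end{lemma}

\begin{proof}
The $M$-bundles at $t_0$ and $t_\mu$ differ by the central twist $\mu(\CO(\pm x))$. For a large multiple $\mu$ of $\lambda$ of the appropriate sign, this twist raises all slopes of $\Fu^-_\CM$ by as much as we like.
\end{proof}

\section{Proofs II --- Sheaves}\label{sec:sheaves}

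\subsection{Passage to the local model}

For a stack $W$ over $\BT_P$, let $\CF_W$ be the $*$-pushforward of the constant complex $V$ along
$$W\times_{\BT_P}\Gamma\longrightarrow W .$$
By Subsection \ref{lattice} and \'etale base change, $\CF_{\CV_{\geqslant P}}$ is the restriction of $\CF$. A map $f:W'\to W$ over $\BT_P$ gives a base change map $f^*\CF_W\to\CF_{W'}$. Let $C(f)$ be its cone, and call $f$ \emph{acyclic} if $C(f)=0$. Smooth maps are acyclic.

\begin{lemma}\label{tacyclic}
For $W=\CV_{\geqslant P}$ and for $W=Y$, the maps $t_0$ and $t_\mu$ are acyclic.
\end{lemma}

\begin{proof}
The map $t_0$ is smooth. For $t_\mu$, consider the surjective maps
$$W^{(3N)}\xrightarrow{\ \tau\ }W^{(2N)}\xrightarrow{\ \tau^{-1}\ }W^{(N)}\xrightarrow{\ \tau\ }W^{(0)} .$$
The composite of any two consecutive arrows is a forgetful map, hence acyclic. Pull the three base change maps back to $W^{(3N)}$. We obtain three composable morphisms whose two consecutive composites are isomorphisms. So all three are isomorphisms. Pullback along a surjection is conservative, so the last arrow is acyclic. Since $W^{(0)}\to W$ is smooth, $t_\mu$ is acyclic.
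\end{proof}

\begin{proposition}\label{rho}
The map $\rho$ is acyclic, so $\rho^*\CF\cong\CF_Y$.
\end{proposition}

\begin{proof}
Let $\rho^{(N)}:Y^{(N)}\to\CV_{\geqslant P}^{(N)}$ be the induced map. Lemma \ref{tacyclic} gives
$$t_0^*C(\rho)\cong C(\rho^{(N)})\cong t_\mu^*C(\rho).$$
The complex $C(\rho)$ vanishes on $Y^+$, where $\rho$ is smooth. Hence it vanishes on $t_0(t_\mu^{-1}Y^+)$ for every $\mu$. Now apply Lemma \ref{cover}.
\end{proof}

\subsection{Descent to $\tBun_P$}

\begin{lemma}\label{ff}
Pullback along any base change of $\Fq^-:\Bun_{P^-}\to\Bun_M$ is fully faithful. It is an equivalence if the new base lies over $\Bun_M^+$.
\end{lemma}

\begin{proof}
Filter $U^-$ by the weights of $\lambda$. This factors $\Fq^-$ into maps, each of which is, v-locally on its target, the stack of torsors under a graded piece $\CA$ of $\Fu^-_\CM$. Locally there is an exact sequence $0\to\CA\to\CA'\to\CA''\to0$ of vector bundles in which $\CA'$ and $\CA''$ have positive slopes. The stack of torsors is then $[\BC(\CA'')/\BC(\CA')]$. By (B2), pullback to $\BC(\CA'')$ is fully faithful both from this quotient and from the base. This proves the first claim. Over $\Bun_M^+$ we may take $\CA''=0$, which proves the second.
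\end{proof}

Define
$$\Phi_P=\sigma^*\rho^*\CF .$$
The map $\rho\sigma$ is the composite of $\CR_P\to\CV_P$ with the section of $\mathsf q$ given by $\CM\mapsto\CM\times^MP^-$.

\begin{proof}[Proof of Theorem \ref{nearby}(a)]
Let $\CG$ be the restriction of $\CF$ to $\CR_P$. It suffices to show that $\CG$ lies in the essential image of $\mathsf q^*$. Restriction to the section then identifies $\CG$ with $\mathsf q^*\Phi_P$, and by full faithfulness this identification is equivariant.

By Lemma \ref{ff}, membership in the essential image may be checked v-locally on $\tBun_P$. By Lemma \ref{cover} we may therefore base change along
$$t_0:\ Z=t_\mu^{-1}\bigl(\tBun_P^+\bigr)\longrightarrow\tBun_P .$$
Let $\CR_Z$ be this base change of $\CR_P$, and let $\CR_Z'$ be the preimage of $Z$ in $\CR_P^{(N)}$.

Over $\tBun_P^+$ every complex on $\CR_P$ is a pullback, by Lemma \ref{ff}. So on $\CR_Z'$ the complex $t_\mu^*\CG$ is pulled back from $Z$. By Lemma \ref{tacyclic} we have $t_0^*\CG\cong t_\mu^*\CG$, so $t_0^*\CG$ is pulled back from $Z$ as well. Finally, $\CR_Z'\to\CR_Z$ is a torsor under $U^-(B^+/\xi^N)$. Pullback along it is fully faithful by (B2). Hence the pullback of $\CG$ to $\CR_Z$ already comes from $Z$.
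\end{proof}

\subsection{A contraction principle for one automorphism}

\begin{lemma}\label{contraction}
Let $\pi:W\to S$, with section $\sigma$ and automorphism $\delta$, be a cone v-locally on $S$. Let $\CG\in D(W)$ be $\delta$-equivariant. Then for every $f\in1+t\Lambda[t]$, the endomorphism $f(\delta^*)$ of
$$N=\operatorname{fib}(\pi_*\CG\to\sigma^*\CG)$$
is invertible.
\end{lemma}

\begin{proof}
Let $g_\bullet:S_\bullet\to S$ be the \v Cech nerve of a v-cover, and let $N_n$ be the analogue of $N$ over $S_n$. By descent on $W$ and on $S$ we have $N=\lim_ng_{n*}N_n$, compatibly with $\delta^*$. So we may assume that $W$ is a cone.

For $n\in\BZ$, let $i_n$ be the inclusion of $\delta^{-n}K$, and set
$$N^n=\operatorname{fib}(\pi_*\CG\to\pi_*i_{n*}i_n^*\CG).$$
This is a decreasing filtered object. It has three properties.

First, $\lim_{n\to+\infty}N^n=0$. Indeed, the interiors of the $\delta^{-n}K$ cover $W$, so locally on $W$ the map $\CG\to i_{n*}i_n^*\CG$ is eventually an isomorphism.

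Second, $\operatorname{colim}_{n\to-\infty}N^n=N$. Indeed, the colimit of the $i_{n*}i_n^*\CG$ is $\sigma_*\sigma^*\CG$, as one sees on geometric points. Since $K$ is proper, $\pi_*$ commutes with colimits of complexes supported on $K$.

Third, $\delta^*$ identifies $N^n$ with $N^{n+1}$. So as an endomorphism of the filtered object, $\delta^*$ is zero on the graded pieces.

Thus $f(\delta^*)$ is the identity on the graded pieces. By the first property it is invertible on each $N^n$. By the second it is invertible on $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nearby}(b)]
By Proposition \ref{rho}, $\Phi_P=\sigma^*\CF_Y$. The action of $\Gamma$ over $\tBun_P$ identifies $Y\times_{\BT_P}\Gamma$ with $\Gamma\times\Bun_P$. Therefore $\pi_*\CF_Y=\Coind(j_*V)$. The required map is the restriction map $\pi_*\CF_Y\to\sigma^*\CF_Y$. Its cone is negligible by Proposition \ref{cone} and Lemma \ref{contraction}.
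\end{proof}

\subsection{Proof of Corollary \ref{pairing}}

Put $J=j_*V$. Theorem \ref{nearby}(b) and evaluation at $1\in\Gamma$ give natural maps
$$R\Gamma(\Gamma,\tilde\Fq^*F\otimes\Phi_P)\longleftarrow R\Gamma(\Gamma,\tilde\Fq^*F\otimes\Coind J)\longrightarrow\tilde\Fq^*F\otimes J .$$
We show that both are isomorphisms at every geometric point.

The functor $R\Gamma(\Gamma,-)$ is a finite limit, so it commutes with pullback and with colimits. At a geometric point, $\tilde\Fq^*F$ is the constant complex $i_b^*F=\operatorname{colim}_K(i_b^*F)^K$, for some $b\in B(M)$. Each $(i_b^*F)^K$ is perfect over $\Lambda$ by (D2). It carries an action of $\Gamma$, because $\Gamma$ is central. It therefore suffices to treat the two maps with $\tilde\Fq^*F$ replaced by a constant complex $Q$ with $\Gamma$-action, perfect over $\Lambda$.

For the right-hand map, $Q\otimes\Coind J\cong\Coind(Q\otimes J)$, and Shapiro's lemma applies.

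The cone of the left-hand map is $R\Gamma(\Gamma,Q\otimes N)$, with $N$ negligible for some $\delta$. Write $\delta_Q$ and $\delta_N$ for the actions of $\delta$ on the two factors. By the Cayley--Hamilton theorem a monic polynomial in $\delta_Q$ kills the cohomology of $Q$. Reversing its coefficients gives $f\in1+t\Lambda[t]$ such that $f(\delta_Q^{-1})$ kills this cohomology. Since $Q$ is bounded, $f(\delta_Q^{-1})$ is nilpotent in $D(\Lambda[\Gamma])$. On $R\Gamma(\Gamma,Q\otimes N)$ the operators $\delta_Q^{-1}$ and $\delta_N$ agree. So $f(\delta_N)$ is both nilpotent and invertible on this complex, which is therefore zero. \qed

\section{Proofs III --- Duality}\label{sec:proofdual}

\subsection{Proof of Theorem \ref{serre}}\label{proofserre}

Let $\bar p_1,\bar p_2:\overline\CV\to\Bun_G$ be the projections. Since $\overline\CV$ is proper over $\Bun_G\times\Bun_G$, the projection formula gives
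$$\Se_V(A)=\bar p_{2!}(\bar p_1^*A\otimes\beta_*V).$$
The union of the strata $\CV_P/\Gamma_M$ with $a_M\leqslant s$ is open. Inside it, the strata with $a_M=s$ are closed and disjoint. Excision gives (a), with $\Se_{V,P}(A)$ the contribution of $\CV_P/\Gamma_M$.

Proposition \ref{strata} gives a filtration of $\Se_{V,P}(A)$ with the finiteness properties stated in (b). Its $m$-th graded piece is the contribution of $\CR_P^m/\Gamma_M$. Let $F$ be the degree $m$ part of $\Fq^-_!\Fp^{-*}A$. It is ULA by (E1). By Theorem \ref{nearby}(a) the kernel on $\CR_P/\Gamma_M$ is pulled back from $\tBun_P/\Gamma_M$. Base change in \eqref{gerbe} and the projection formula show that the graded piece is
$$\tilde\Fp_!\bigl((\tilde\Fq^*F\otimes\Phi_P)_{h\Gamma_M}\bigr).$$
By Corollary \ref{pairing} this equals $\tilde\Fp_!(\tilde\Fq^*F\otimes j_*V)[a_M]$.

Over a quasi-compact open substack of $\Bun_G$, the stack $\tBun_P^m$ meets only finitely many components of $\Bun_M$. Indeed, the degrees of the $G$-dominant characters of $M$ are bounded above there, and $\chi$ lies in the interior of their cone. So Lemma \ref{star} applies, and the graded piece is $\Fp_*\Fq^*F\otimes V[a_M]$. The normalizing factors $L$ and $L^{-1}$ cancel, so by (E1)
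$$\Fp_*\Fq^*F=\Eis_{P*}\CT^m_{P^-!}(A)\cong\Eis_{P*}\CT^m_{P*}(A).$$
Every step is natural in $A$ and $V$. \qed

\medskip

We may run the same computation on the open substack $\Bun_{P^-}\times_{\Bun_M}\Bun_P$ of $\CV_P$. This replaces $j_*$ by $j_!$, and for $V=\Lambda$ it gives $\Eis_{P!}\CT_{P^-!}(A)[a_M]$. That is the contribution used to define $\epsilon$.

\subsection{Proof of Theorem \ref{duality}}

\begin{lemma}\label{kernel}
For compact $A$ we have $\Se_V(A)\cong\sHom(\DBZ A,V)$, naturally in $A$ and $V$.
\end{lemma}

\begin{proof}
Let $C$ be compact. Applying (D3) for $G$ and for $G\times G$, we get
\begin{align*}
\RHom(C,\Se_VA)&=R\Gamma_c\bigl(\Bun_G\times\Bun_G,(A\boxtimes\DBZ C)\otimes\Delta_*V\bigr)\\
&=\RHom(\DBZ A\boxtimes C,\Delta_*V)\\
&=\RHom(\DBZ A\otimes C,V).
\end{align*}
Since compact objects generate, the lemma follows.
\end{proof}

Now let $A$ be compact and ULA. By Theorem \ref{serre}, the functor $V\mapsto\Se_V(A)$ commutes with direct sums. For compact $C$ put
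$$Q=R\Gamma_c(\Bun_G,\DBZ A\otimes C)=\RHom(\DBZ C,\DBZ A).$$
By Lemma \ref{kernel}, $\RHom_\Lambda(Q,V)=\RHom(C,\Se_VA)$. This commutes with direct sums in $V$, so $Q$ is perfect. By (D2), $\DBZ A$ is ULA. Consequently
$$\DBZ A\cong\DV\DV\DBZ A\cong\DV\Se(A).$$

Apply $\DV$ to the filtrations of Theorem \ref{serre}. Over a quasi-compact open substack they are finite and involve finitely many components $\alpha$ of $\Bun_M$. By (E3),
$$\Eis_{P*}\CT^\alpha_{P*}(A)\cong\DV\bigl(\Eis_{P!}\CT^\alpha_{P!}(\DV A)\bigr).$$
The complex in parentheses is ULA by (E1) and (E2), so it is its own double dual. This gives the stated graded pieces. \qed

\subsection{Proof of Theorem \ref{GS}}

\emph{Existence of a lift.} The excursion algebra of $G$ maps to $\pi_0$ of the endomorphisms of the identity of $D(\Bun_G)$. On the stratum of $b$ it acts through the excursion algebra of $G_b$ \cite[Thms. IX.5.1, IX.7.2]{FS}. By \cite[Cor. 1.8 and the proof of Thm. 1.2]{DHKM}, every finitely generated smooth representation of $G_b(E)$ is admissible over a finitely generated subalgebra of the excursion algebra of $G$. Such representations are also noetherian.

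By (D1), the stalks of $A$ have finitely many non-zero cohomology representations in all, and each is finitely generated. So there are excursion operators $t_1,\dots,t_n$ over which all of them are admissible.

An endomorphism $t$ of the identity functor lifts every object to a $\Lambda[t]$-module. Endomorphisms of the identity persist under extension of scalars, so we may repeat this for $t_1,\dots,t_n$ in turn. We obtain a lift of $A$ to $D(\Bun_G,R)$. Each $(i_b^*A)^K$ has bounded and finitely generated cohomology over the regular ring $R$. So the lift is ULA.

\emph{The filtration.} Fix a ULA lift. For $A'\in D(\Bun_G,R)$, the Koszul resolution of $R$ over $R\otimes_\Lambda R$ gives
\begin{align*}
\RHom_R(A,A')&=\RHom_{R\otimes R}\bigl(R,\RHom_\Lambda(A,A')\bigr)\\
&=R\Gamma_c(\Bun_G,\DBZ A\otimes_RA')[-n].
\end{align*}
So $A$ is compact over $R$, and its Bernstein--Zelevinsky dual over $R$ is $\DBZ A[-n]$. Apply Theorem \ref{duality} with coefficients in $R$, and shift by $n$. The result follows, because $\Eis_{P!}$ and $\CT_{P!}$ commute with restriction of scalars. \qed

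\subsection{Proof of Proposition \ref{bernstein}}

We omit the factors $L^{\pm1}$, which cancel. Put $\Gamma=\Gamma_M$ and $F=\Fq^-_!\Fp^{-*}A$. By base change, the constant term $\Fq^-_!\Fp^{-*}\Se(A)$ is a $!$-pushforward from $\overline\CV\times_{\Bun_G}\Bun_{P^-}$, where the reduction is on $\CE_2$.

Let $\CU\subset\CV_{\geqslant P}\times_{\Bun_G}\Bun_{P^-}$ be the open substack where $\varphi$ lies everywhere in $P^-\Fs(\BA_P)G$. On it, $e_P\varphi$ defines a reduction of $\CE_1$ to $P^-$ and an isomorphism between the two induced $M$-bundles. By the mirror image of \eqref{retraction}, these data together with $c$ determine the point. So
$$\CU\cong\Bun_{P^-}\times\BT_P .$$
The group $\Gamma$ translates $c$ and rescales the isomorphism of $M$-bundles. Hence the contribution of $\CU/\Gamma$ is $(F\otimes\mathcal C)_{h\Gamma}$. Here $\mathcal C$ is the module of functions on $\Gamma$ whose support has relatively compact image in $\BT_P$.

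Let $\mathcal C_0\subset\mathcal C$ consist of the functions supported on finitely many cosets of $\Gamma_G$. The map
$$(F\otimes\mathcal C)_{h\Gamma}\longrightarrow\Fq^-_!\Fp^{-*}\Se(A)$$
is compatible with the filtrations by strata. The graded pieces of its source come from $\mathcal C_0$ and $\mathcal C/\mathcal C_0$. As in Subsection \ref{proofserre}, they are $F[a_G]$ and $F[a_M]$.

Over $c=1$ the substack $\CU$ is the whole fiber, so the map is the identity on the first graded piece. Over $c=c_P$ it is the locus in
$$\Bun_{P^-}\times_{\Bun_M}\Bun_P\times_{\Bun_G}\Bun_{P^-}$$
where the last two reductions are transversal. So on the second graded piece the map is induced by $\eta$. Therefore $\CT_{P^-!}(\epsilon)\circ\eta$ is the connecting map of the sequence
$$0\to\mathcal C_0\to\mathcal C\to\mathcal C/\mathcal C_0\to0,$$
after tensoring with $F$ and taking homology.

Write $\Gamma=\Gamma_G\times\BZ$. All three modules are coinduced along $\Gamma_G$, so we may assume $\Gamma=z^\BZ$. Then $\mathcal C_0=\Lambda[z^{\pm1}]$ and $\mathcal C=\Lambda(\!(z)\!)$. The isomorphism of Corollary \ref{pairing} is made from the map $\Coind\Lambda\to\mathcal C/\mathcal C_0$ and from evaluation at the origin. Truncation to non-negative powers of $z$ lifts the first of these maps to a $\Lambda$-linear map into $\mathcal C$. On Koszul complexes, the connecting map is the commutator of this lift with $z$. Up to sign and translation, this commutator is evaluation at the origin. So the connecting map is $\pm\mathrm{id}$. \qed

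\end{document}
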